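\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\ev}{{\rm e}}
\newcommand{\od}{{\rm o}}
\newcommand{\eps}{\varepsilon}

\title{Finite-time blow-up and non-uniqueness in a one-dimensional system of cross-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
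A basic question on cross-diffusion systems with an entropy structure is whether they are globally well-posed at least in one space dimension. We show that they are not. We consider the multi-species size-exclusion system with constant positive exchange rates, in which a convex quadratic interaction energy is added to the mixing entropy. For a suitable number of species and suitable coefficients, we construct a smooth positive initial datum on an interval, with zero-flux boundary conditions, whose solution becomes discontinuous in finite time and then has two different continuations. Both are smooth except at one point of space-time and satisfy the entropy identity. To our knowledge, these are the first singular solutions of a uniformly parabolic system in divergence form in dimension one. The proof combines a corrugation argument with the use of dilute species as catalysts.
\end{abstract}

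\section{Introduction}

Cross-diffusion systems with size exclusion describe crowded mixtures, such as alloys, thin films or populations of cells, in which particles move by trading places. We study the following model. Let $\Omega\subset\R^d$ be a bounded domain. The volume fractions $u=(u_0,\dots,u_n)$ solve
\begin{equation}\label{eq:sys}
\partial_tu_i-\nabla\cdot\Big[\sum_{j\ne i}K_{ij}\Big(u_j\nabla u_i-u_i\nabla u_j+u_iu_j\nabla\big((Bu)_i-(Bu)_j\big)\Big)\Big]=0,\qquad i=0,\dots,n,
\end{equation}
with no-flux boundary conditions and the constraints $u_i\ge0$, $\sum_iu_i=1$. The exchange rates $K_{ij}=K_{ji}>0$ are constants, and $B$ is a constant symmetric matrix. The bracket equals $\sum_jK_{ij}u_iu_j\nabla(\partial_ih-\partial_jh)$, where
\begin{equation}\label{eq:h}
h(u)=\sum_{i=0}^nu_i\log u_i+\frac12\,u\cdot Bu
\end{equation}
is the regular-solution, or Flory--Huggins, free energy. Thus \eqref{eq:sys} is the second-order part of the multicomponent Cahn--Hilliard model \cite{EG}, and a local version of the model in \cite{BBP}. We only consider positive semidefinite $B$, so that $h$ is strictly convex and there is no phase separation. For $B=0$ one obtains the system of \cite{BE,BBEP}.

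\medskip

Global weak solutions are provided by the boundedness-by-entropy method \cite{J,BE}. Much less is known about their regularity and uniqueness. For $B=0$ and rates close to one another, Berendsen, Burger, Ehrlacher and Pietschmann \cite{BBEP} constructed global strong solutions and deduced that weak solutions with $H^1$ data are unique in dimension one; see also \cite{SW}. Without a closeness assumption, one has weak-strong uniqueness for several classes of volume-filling systems \cite{HB,HJ,GHJ}, as well as partial regularity \cite{BRZ}. For the related Maxwell--Stefan equations, Bothe \cite{Bo1,Bo2,Bo3} recently obtained global strong solutions for three species and for special families of coefficients.

In the opposite direction, smooth solutions of parabolic systems with specially designed coefficients can become singular when $d\ge3$ (Star\'a and John \cite{SJ}) and when $d=2$ (Mooney \cite{M}). We know of no such example for $d=1$, even among linear systems in divergence form with bounded measurable coefficients. The recent examples of non-uniqueness in \cite{CJSY,EP} concern cross-diffusion systems that are not parabolic. It therefore remained possible that, in dimension one, the conclusions of \cite{BBEP} follow from the entropy structure alone.

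\medskip

The purpose of this article is to show that both conclusions fail, and that they fail within the constant-coefficient family \eqref{eq:sys}. In dimension one, a smooth positive solution can become discontinuous in finite time and can then be continued in two ways. The number of species in our example is large, and we do not estimate it. We also need $B\ne0$. The case of constant rates with $B=0$ is not decided here, although Remark~\ref{rem:B0} gives blow-up for $B=0$ with rates depending on the composition.

The construction rests on two observations. The first is the identity
\begin{equation}\label{eq:null}
\partial_tV\cdot\partial_x^2V=\partial_x(\partial_tV\cdot\partial_xV)-\tfrac12\partial_t|\partial_xV|^2 .
\end{equation}
Positivity of the left-hand side means that $\partial_xV$ solves some linear parabolic system. The right-hand side depends only on the metric induced by $V$ on space-time, and this metric can be prescribed approximately by the spirals of Nash \cite{N}. The second observation is that a dilute species in \eqref{eq:sys} can set the rate at which two other species are exchanged while being almost unaffected by this exchange. Such catalysts allow the system to generate the coefficients of the linear problem by itself. Spiralling self-similar solutions appear in \cite{M}, non-uniqueness through forward self-similar solutions goes back to Jia and \v Sver\'ak \cite{JS}, and the assembly of a blow-up mechanism from simple components is in the spirit of Tao \cite{T}.

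Section~\ref{sec:main} contains the statements. In Section~\ref{sec:ss} we construct two self-similar solutions on the line with a common past. In Section~\ref{sec:int} we transfer them to a bounded interval.

\section{Main results}\label{sec:main}

\subsection{Notation and preliminaries}

From now on $d=1$, and a prime denotes $\partial_x$. Let
\[
\cP=\Big\{u\in(0,\infty)^{n+1}:\sum_{i=0}^nu_i=1\Big\},\qquad
\cD=\Big\{U\in(0,\infty)^n:\sum_{i=1}^nU_i<1\Big\},
\]
and identify $u\in\cP$ with $U=(u_1,\dots,u_n)\in\cD$.

\begin{assumption}\label{ass}
$K_{ij}=K_{ji}>0$ for all $i\ne j$, and $B$ is symmetric and positive semidefinite.
\end{assumption}

In the variable $U$, system \eqref{eq:sys} reads
\begin{equation}\label{eq:red}
\partial_tU=(A(U)U')',\qquad A=\mathbb M\,D^2h,\qquad
\zeta\cdot\mathbb M\zeta=\sum_{0\le i<j\le n}K_{ij}u_iu_j(\zeta_i-\zeta_j)^2\quad(\zeta_0=0).
\end{equation}
The entries of $A$ are polynomials. Let $h_0=\sum_iu_i\log u_i$ and $K^-=\min K_{ij}$. Since $\mathbb M\ge K^-(D^2h_0)^{-1}$ and $D^2h\ge D^2h_0$, the symmetric matrix $D^2h\,A$ satisfies
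\[
D^2h\,A\ge K^-D^2h_0 .
\]
Hence \cite[Theorem~2]{J} applies, with the same coercivity constant as for $B=0$. A \emph{weak solution} on $(0,T)\times\Omega$ is a function $u\in L^2(0,T;H^1)$ with values in $\overline\cP$ and $\partial_tu\in L^2(0,T;(H^1)')$ which satisfies \eqref{eq:sys} and the no-flux condition weakly. As in \cite{BBEP}, it is \emph{strong} if $u\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$.

\subsection{Main results}

\begin{theorem}[Self-similar solutions with a common past]\label{thm:ss}
There exist $n$, coefficients $K,B$ satisfying Assumption~\ref{ass}, and two solutions $u^1,u^2\in C^\infty(\R^2\setminus\{0\};\cP)$ of \eqref{eq:sys} such that
\begin{itemize}
\item[(i)] $U^k=(v^k)'$, where $\partial_tv^k=A((v^k)')(v^k)''$ and $v^k(16t,4x)=4v^k(t,x)$, so that $u^k(16t,4x)=u^k(t,x)$;
\item[(ii)] $u^1=u^2$ for $t\le0$, but $u^1\not\equiv u^2$;
\item[(iii)] $u^1(0,\cdot)$ is nonconstant on each of the half-lines $\pm x>0$.
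\end{itemize}
\end{theorem}

\begin{theorem}[Blow-up and non-uniqueness in $d=1$]\label{thm:int}
Let $n,K,B$ be as in Theorem~\ref{thm:ss} and let $\Omega=(-1,1)$. There exist $0<T_*<T$, a datum $u^0\in C^\infty(\overline\Omega;\cP)$, and two weak solutions $u,\tilde u$ of \eqref{eq:sys} on $(0,T)\times\Omega$ with this datum, such that
\begin{itemize}
\item[(i)] both take values in a compact subset of $\cP$ and are smooth on $([0,T]\times\overline\Omega)\setminus\{(T_*,0)\}$;
\item[(ii)] they coincide for $t\le T_*$, and $u(T_*,x)$ has no limit as $x\to0^+$ or as $x\to0^-$;
\item[(iii)] they differ in every neighbourhood of $(T_*,0)$.
\end{itemize}
\end{theorem}

By (i) and the chain rule, both solutions satisfy the entropy identity
\[
\frac d{dt}\int_\Omega h(U)=-\int_\Omega U'\cdot D^2h(U)A(U)U',
\]
so no entropy condition of this kind selects one of them. By \cite{J}, both extend to global weak solutions. Adding dummy variables gives blow-up and non-uniqueness on $(-1,1)^d$ for every $d$.

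\begin{corollary}\label{cor}
For the datum $u^0$ of Theorem~\ref{thm:int}, system \eqref{eq:sys} has no strong solution on $(0,T_*)\times\Omega$.
\end{corollary}

\section{Proof of Theorem~\ref{thm:ss}}\label{sec:ss}

We first solve a linear problem with prescribed coefficients. We then replace these coefficients, in several steps, by unknowns of a larger system. The last of these systems is \eqref{eq:sys}.

Set $\R^2_*=\R^2\setminus\{0\}$ and
\[
\delta_r(t,x)=(r^2t,rx),\qquad\varrho=(t^2+x^4)^{1/4},\qquad\cR_r=\{r\le\varrho<4r\}.
\]
A function $z$ on $\R^2_*$ has \emph{degree} $k$ if $z\circ\delta_4=4^kz$. Norms of such functions are taken on a fixed compact neighbourhood of $\overline{\cR_1}$ in $\R^2_*$. Functions of degree $0$ live on the compact torus $\R^2_*/\delta_4$. For $z$ of degree $k$ put
\[
z^\sharp=2^{-k}z\circ\delta_2,\qquad z^\ev=\tfrac12(z+z^\sharp),\qquad z^\od=\tfrac12(z-z^\sharp).
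\]
The involution $\sharp$ commutes with products and derivatives. The words \emph{even} and \emph{odd} always refer to it.

Let $X$ be the space of functions of degree $1$ in $W^{1,2}_{4,\rm loc}(\R^2_*)$, that is, with $z,z',z'',\partial_tz\in L^4_{\rm loc}$. Let $Y$ be the space of functions of degree $-1$ in $L^4_{\rm loc}(\R^2_*)$. We write $X_+,Y_+$ for the subspaces of functions vanishing for $t<0$, and $X_-,Y_-$ for the spaces of restrictions to $t<0$. To construct two solutions at once we use
\[
\bX=\{(z^1,z^2)\in X^2:\ z^1=z^2\text{ for }t<0\}=X\oplus X_+,
\]
where $X$ is identified with the diagonal and $X_+$ with the pairs $(0,z)$. The space $\bY$ is defined in the same way. All operations on pairs are componentwise.

We use the following standard facts \cite{LSU,So}, in which H\"older spaces are parabolic. The map $z\mapsto z'$ sends $W^{1,2}_4$ locally into $C^{1/4}$, hence compactly into $C^0$. Let $L=\partial_t-A\partial_x^2-A_1\partial_x$, where $A$ is a continuous matrix field with spectrum in $\{\operatorname{Re}>0\}$ and $A_1$ is bounded. On backward parabolic cylinders,
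\begin{equation}\label{eq:Lp}
\|z\|_{W^{1,2}_4(Q_{r/2})}\le C\big(\|Lz\|_{L^4(Q_r)}+\|z\|_{L^4(Q_r)}\big).
\end{equation}
If the coefficients are H\"older continuous or smoother, the corresponding Schauder estimates and regularity hold, also up to a lateral side on which $z$ is constant. On a rectangle, the Cauchy--Dirichlet problem for $L$ with zero data and right-hand side in $L^4$ is uniquely solvable in $W^{1,2}_4$.

\subsection{Auxiliary lemmata}

A zero of a map between Banach spaces is called \emph{regular} if the derivative there is onto.

\begin{lemma}\label{lem:ift}
\begin{itemize}
\item[(i)] Let $\cF_j$ be maps that are uniformly bounded in $C^2$ near $z_0$, with $\cF_j(z_0)\to0$. Assume that the images of the unit ball under $D\cF_j(z_0)$ contain a fixed ball centred at $0$. Then for large $j$ there are regular zeros $z_j$ of $\cF_j$ with $z_j\to z_0$. In particular, regular zeros persist under $C^2$-small perturbations.
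\item[(ii)] Let $\cF(z,p)$ be $C^2$ near a zero $(z_0,p_0)\in Z\times P$. Assume that, at this point, $D_z\cF$ is Fredholm and $D\cF$ has dense range. Let $P_0$ be a dense subspace of $P$. Then, arbitrarily close to $(z_0,p_0)$, there is a point which is a regular zero of the restriction of $\cF$ to $Z\times P_1$ for some finite-dimensional $P_1\subset P_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) is the theorem of Graves \cite{G}, together with the openness of surjectivity. For (ii), the range of $D_z\cF$ is closed and of finite codimension. Hence there is a finite-dimensional $E\subset P_0$ such that $D\cF$ is onto on $Z\times E$. Take $p_j\in P_0$ with $p_j\to p_0$, apply (i) to $(z,e)\mapsto\cF(z,p_j+e)$, and put $P_1=E+\R p_j$.
\end{proof}

\begin{lemma}[Density]\label{lem:dense}
\begin{itemize}
\item[(i)] For $k=1,2$, the functions $\partial_x^kw$ with $w\in X$ smooth are dense among the $L^4_{\rm loc}$ functions of degree $1-k$. The same holds for pairs.
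\item[(ii)] Every smooth function of degree $0$ is a limit in $C^{1/4}$ of functions $w'$ with $w\in X$ smooth.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Hahn--Banach theorem and the functions $w=\sum_{j\in\mathbb Z}4^{-j}\varphi\circ\delta_{4^j}$, $\varphi\in C_c^\infty(\R^2_*)$.

(i) On each half-plane $\pm t>0$ (for pairs, on the past and on each of the two futures), an annihilating functional is represented by a function $\Psi$ of degree $k-4$, integrable on each $\cR_r$, with $\partial_x^k\Psi=0$. Thus $\Psi=a(t)+xb(t)$, where $a(16t)=4^{k-4}a(t)$ and $b(16t)=4^{k-5}b(t)$. Both $a$ and $b$ are integrable near $t=0$, so they vanish.

(ii) An annihilating functional lifts to a distribution $\Psi$ on $\R^2_*$ which is locally bounded in the $C^{1/4}$ norm of the test function and satisfies $\langle\Psi,\varphi\circ\delta_4\rangle=\langle\Psi,\varphi\rangle$ and $\Psi'=0$. On each half-plane $\pm x>0$ it is a distribution $a(t)$ on $\R$. For $\chi\in C_c^\infty(\R)$ and $j\ge0$,
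\[
4^j|\langle a,\chi\rangle|=|\langle a,\chi(16^j\cdot)\rangle|\le C4^{j/4}.
\]
Hence $a=0$. Since $\Psi'=0$, it follows that $\Psi=0$.
\end{proof}

Write $H_\Lambda=\partial_t-\Lambda\partial_x^2$ for $\Lambda>0$, and $H=H_1$.

\begin{lemma}[The heat operator]\label{lem:heat}
\begin{itemize}
\item[(i)] The operator $H_\Lambda:X\to Y$ has kernel $\R x$, and its range is the kernel of a bounded functional $\ell_\Lambda\ne0$ which vanishes on odd functions. The same holds for $H_\Lambda:\bX\to\bY$. Moreover, $H_\Lambda$ is an isomorphism between the odd subspaces, and from $X_+$ to $Y_+$.
\item[(ii)] On the odd subspace of $\bY$, the operators $T_\Lambda=\Lambda\partial_x^2H_\Lambda^{-1}$ are uniformly bounded and converge strongly to $-I$ as $\Lambda\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G_\Lambda$ be the fundamental solution of $H_\Lambda$ and $k_\Lambda=\Lambda G_\Lambda''$. Convolution with $k_\Lambda$ is bounded on $L^2(\R^2)$ and on $L^4(\R^2)$, and
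\[
\int|k_\Lambda(t,x)|\,dt\le\frac C{|x|},\qquad\int|k_\Lambda(t,x)|\,dx\le\frac C{|t|}.
\]
Rescaling time shows that these bounds do not depend on $\Lambda$. Let $\|S\|_Y\le1$ and $S_r=S1_{\cR_r}$ for $r\in4^{\mathbb Z}$, so that $\|S_r\|_{L^4}\le Cr^{-1/4}$. Suppose $r\notin\{\frac14,1,4\}$ and put $R=\max(1,r)$. A point of $\cR_1$ and a point of $\cR_r$ differ by at least $cR$ in $x$ or by at least $cR^2$ in $t$. We split the kernel accordingly and use Young's inequality in $t$, respectively in $x$:
\[
\|k_\Lambda*S_r\|_{L^4(\cR_1)}\le\frac CR\|S_r\|_{L^1_xL^4_t}+\frac C{R^2}\|S_r\|_{L^1_tL^4_x}\le C\Big(\frac{r^{1/2}}R+\frac{r^{5/4}}{R^2}\Big).
\]
This is summable in $r$. Hence $g=\sum_rk_\Lambda*S_r$ belongs to $Y$, and $\|g\|_Y\le C$ uniformly in $\Lambda$. The series also converges in $L^2(\{\varrho<4\})$: for large $r$ the same estimate applies there, and for small $r$ we use $\|S_r\|_{L^2}\le Cr^{1/2}$. Therefore $\partial_tg=\Lambda(g+S)''$ on all of $\R^2$. By the Poincar\'e lemma, applied twice, there is a distribution $\phi$ with $\Lambda\phi''=g$ and $\partial_t\phi=g+S$. Thus
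\begin{equation}\label{eq:prim}
H_\Lambda\phi=S\ \text{ on }\R^2,\qquad\phi''\in Y .
\end{equation}
The difference of two solutions of \eqref{eq:prim} is smooth at the origin, and its second derivative has degree $-1$. So it is an affine function of $x$. In particular $\frac14\phi\circ\delta_4-\phi=a+\ell_\Lambda(S)x$, where the number $\ell_\Lambda(S)$ does not depend on the choice of $\phi$. Adding a constant to $\phi$, we can assume $a=0$.

If $\phi\in X$ or $\phi=x\log\varrho$, then by scaling $\partial_t\phi$ and $\phi''$ have no singular part at the origin, so $\phi$ solves \eqref{eq:prim} for some $S\in Y$. This identifies the kernel and the range of $H_\Lambda$, and the second example shows $\ell_\Lambda\neq0$. A range of finite codimension is closed, so $\ell_\Lambda$ is bounded. Replacing $\phi$ by $\frac12\phi\circ\delta_2$ gives $\ell_\Lambda(S^\sharp)=\ell_\Lambda(S)$. If $S\in Y_+$, then $g\in Y_+$ and we can take $\phi=0$ for $t<0$, so that $\phi\in X_+$. Since $x$ is even and $x\notin X_+$, (i) follows.

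For odd $S$ we have $T_\Lambda S=g$, which gives the uniform bound. For odd $\psi\in\bX$,
\[
T_\Lambda\psi''=-\psi''+\Lambda^{-1}T_\Lambda\partial_t\psi\longrightarrow-\psi'',
\]
and Lemma~\ref{lem:dense}(i) completes the proof.
\end{proof}

We write $\ell=\ell_1$.

\begin{lemma}\label{lem:fred}
Let $A$ be a continuous matrix field of degree $0$ with spectrum in $\{\operatorname{Re}>0\}$, and let the entries of $A_1$ belong to $Y$ (or let $A,A_1$ be pairs of such fields which agree for $t<0$). Then $\partial_t-A\partial_x^2-A_1\partial_x$ is Fredholm on vector-valued functions in $X$, $\bX$, $X_+$ or $X_-$. In the first three cases its index is zero.
\end{lemma}

\begin{proof}
The first-order term is compact. By \eqref{eq:Lp}, the operators $\partial_t-((1-s)A+sI)\partial_x^2$, $0\le s\le1$, have closed range and finite-dimensional kernel. Their index is therefore that of $H$. It is zero on $X$, $\bX$ and $X_+$ by Lemma~\ref{lem:heat}. It is finite on $X_-$, as one sees by extending the right-hand side by zero.
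\end{proof}

\subsection{A singular solution of a linear problem}

\begin{lemma}\label{lem:seed}
There is a smooth odd map $V:\R^2_*\to\R^k$ of degree $1$, for some $k\ge2$, such that $\partial_tV\cdot V''>0$ everywhere.
\end{lemma}

\begin{proof}
Consider the Riemannian metric $\mathfrak g$ on $\R^2_*$ with components
\[
\mathfrak g_{xx}=2-\frac t{\varrho^2},\qquad\mathfrak g_{xt}=\frac x{4\varrho^2},\qquad\mathfrak g_{tt}=\frac1{\varrho^2}.
\]
It satisfies
\[
\partial_x\mathfrak g_{xt}-\tfrac12\partial_t\mathfrak g_{xx}=\frac{t^2-x^4}{4\varrho^6}+\frac{x^4}{2\varrho^6}=\frac1{4\varrho^2}.
\]
The metric $\varrho^{-2}\mathfrak g$ descends to the torus $\R^2_*/\delta_2$. Locally, every metric is a combination of three squares of differentials with smooth positive coefficients. A partition of unity $\sum\chi_j^2=1$ therefore gives, as in \cite{N}, a finite decomposition $\varrho^{-2}\mathfrak g=\sum_la_l^2\,d\theta_l^2$ with $a_l,\theta_l$ smooth on this torus. Let $V$ have the complex components
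\[
V_l=\omega^{-1}\varrho\,a_l\exp\big(i\omega\theta_l+i\pi\log_2\varrho\big).
\]
Then $V\circ\delta_2=-2V$, and
\[
|dV|^2=\sum_l\Big(\varrho^2a_l^2\big(d\theta_l+\tfrac\pi\omega\,d\log_2\varrho\big)^2+\omega^{-2}\big(d(\varrho a_l)\big)^2\Big)\longrightarrow\mathfrak g
\]
in $C^1$ as $\omega\to\infty$. We conclude with \eqref{eq:null}.
\end{proof}

Next we turn this inequality into a system of exchanges. Let $\cE=\{(i,j):0\le i<j\le N\}$. For $(c_{ij})\in\R^\cE$ and $g\in\R^N$ put
\[
(M(c)g)_i=\sum_{0\le j\le N,\ j\ne i}c_{ij}(g_i-g_j),\qquad1\le i\le N,
\]
with $c_{ji}=c_{ij}$ and $g_0=0$. The matrix $M(c)$ is symmetric, and it is positive definite if all $c_{ij}>0$. If $g\ne0$, the graph with edges $\{g_i\ne g_j\}$ is connected. Consequently,
\begin{equation}\label{eq:onto}
c\mapsto M(c)g\ \text{ maps $\R^\cE$ onto $\R^N$ whenever }g\ne0 .
\end{equation}

\begin{proposition}\label{prop:lin}
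There exist $N$, a smooth $v\in X^N$ and smooth functions $c_{ij}>0$ of degree $0$ such that $\partial_tv=M(c)v''$ and
\begin{equation}\label{eq:nd}
v''\text{ and }\partial_tv^\od\text{ vanish nowhere},\qquad\ell(v_1'')\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dense}(i), there is a smooth $\psi\in X$ with $\ell(\psi'')\ne0$. We append a small multiple of $\psi$ to the map $V$ of Lemma~\ref{lem:seed} and keep the notation $V$, $k$. By compactness, $\partial_tV\cdot V''\ge\beta|\partial_tV||V''|>0$ for some $\beta>0$.

We claim that there are unit vectors $\sigma_1,\dots,\sigma_N$, spanning $\R^k$ and with sum zero, such that
\begin{equation}\label{eq:cap}
\sum_{i\in E}\sigma_i\cdot q>0
\end{equation}
whenever $p,q$ are unit vectors with $p\cdot q\ge\beta$, and $E\ne\emptyset$ satisfies $\{i:\sigma_i\cdot p>s\}\subset E\subset\{i:\sigma_i\cdot p\ge s\}$ for some $s\ge0$. Indeed, there is $s_0<1$ such that every term is positive if $s\ge s_0$. Take symmetric point sets which become equidistributed on the sphere. Then $N^{-1}\sum_E\sigma_i$ converges to the integral of $\sigma$ over the cap $\{\sigma\cdot p>s\}$ with respect to the normalized surface measure. The convergence is uniform in $p$, $s\in[0,s_0]$ and $E$, because boundaries of caps are null sets. The integral equals $\lambda(s)p$ with $\lambda(s)\ge\lambda(s_0)>0$, and the claim follows.

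Set $v_i=\sigma_i\cdot V$ and $v_0=0$. After relabelling, \eqref{eq:nd} holds. Fix a point and write $g_i=v_i''$, $J_i=\partial_tv_i$ for $0\le i\le N$. By \eqref{eq:onto}, the vectors $(g_i-g_j)(e_i-e_j)$ span the space of zero-sum vectors in $\R^{N+1}$, which contains $J$. By duality, $J$ is a combination of them with positive coefficients provided that $\zeta\cdot J>0$ for every nonconstant $\zeta$ satisfying $(\zeta_i-\zeta_j)(g_i-g_j)\ge0$ for all $i,j$. It suffices to show $\sum_EJ_i>0$ for every nonempty proper superlevel set $E$ of such a $\zeta$. We have $\min_Eg\ge\max_{E^c}g$. If $0\notin E$, we apply \eqref{eq:cap} to the directions $p,q$ of $V''$ and $\partial_tV$. If $0\in E$, we apply it to $E^c$, $-p$ and $-q$.

Thus $\partial_tv=M(c)v''$ has a positive solution $c$ at each point. By \eqref{eq:onto} it has a smooth positive solution near each point, and a partition of unity on $\R^2_*/\delta_4$ gives a global one.
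\end{proof}

Already $f=v'$ is a bounded solution of the symmetric, uniformly parabolic system $\partial_tf=(M(c)f')'$ which is smooth for $t<0$ and discontinuous at the origin.

\subsection{The coefficients as densities of catalysts}

We now require the coefficients to solve drift-diffusion equations:
\begin{equation}\label{eq:open}
\partial_tv=M(c)v'',\qquad Hw_m=c_m\phi_m'',\qquad c_m=w_m',\qquad m\in\cE\cup\cA .
\end{equation}
Here $\cA$ is a finite set of additional indices. The corresponding $c_a$ do not enter $M(c)$; they serve as coordinates on space-time. Put
\[
\bar c=(c_a^\ev)_{a\in\cA},\qquad J=\partial_tv^\od,\qquad\cA_0=\cA\cup\{0\},\qquad c_0=1 .
\]
For a family $\Phi$ of functions $\Phi_{ai}:\R^\cA\to\R$ define
\[
S[\Phi]=\sum_{a\in\cA_0}\sum_{i=1}^Nc_a\,\Phi_{ai}(\bar c)\,J_i .
\]

\begin{proposition}\label{prop:cat}
System \eqref{eq:open} has a smooth solution with $v_i,w_m,\phi_m\in\bX$ and $c_m>0$, which satisfies \eqref{eq:nd} and $c^1\not\equiv c^2$. Moreover, the space $\mathcal S=\{S[\Phi]:\Phi\text{ smooth}\}$ is dense in $\bY$ and contains every $H\phi_m$.
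\end{proposition}

\begin{proof}
\emph{Step 1 (The indices in $\cE$).} We work in $X$ and start from Proposition~\ref{prop:lin}. Apply Lemma~\ref{lem:ift}(ii) to $(v,c)\mapsto\partial_tv-M(c)v''$, with $c$ in the closure of the smooth functions in $C^{1/4}$. Its hypotheses hold by Lemma~\ref{lem:fred} and \eqref{eq:onto}. In view of Lemma~\ref{lem:dense}(ii), we obtain a nearby solution with $c_m=w_m'$ and $w_m\in X$ smooth. By Schauder estimates, the new $v$ is smooth and close to the old one in $C^{2+1/4}$, so \eqref{eq:nd} persists.

Next consider
\[
(v,w;b)\longmapsto\big(\partial_tv-M(w')v'',\ (Hw_m-w_m'b_m)_{m\in\cE}\big),\qquad b_m\in Y,
\]
at the zero given by $b_m=Hw_m/w_m'$. The derivative in $(v,w)$ is Fredholm. Variations of $b$ give all of the second component. Variations of $w$ give a dense subspace in the first, by Lemma~\ref{lem:dense}(i) and \eqref{eq:onto}. Lemmata~\ref{lem:ift}(ii) and~\ref{lem:dense}(i) therefore give a nearby zero with $b_m=\phi_m''$ and $\phi_m\in X$ smooth. This solution is smooth. Its coefficients $c_m$ are close to the previous ones in $C^{1/4}$, so $c_m>0$ and \eqref{eq:nd} persist. We now fix $v$.

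\emph{Step 2 (Coordinates).} Let $\chi$ be smooth of degree $3$, and consider the equation
\[
H\hat w=(1+\eps\hat w')(H\chi+\tau v_1)''
\]
for $(\hat w,\tau)\in X\times\R$. For $\eps=0$ it has the solution $(\chi'',0)$, which is regular because $\ell(v_1'')\ne0$. So it has solutions converging to $(\chi'',0)$ as $\eps\to0$. By Schauder estimates they converge in every $C^j$. The functions $w=x+\eps\hat w$ and $\phi=\eps(H\chi+\tau v_1)$ satisfy $Hw=w'\phi''$, and $w'=1+\eps(\chi'''+o(1))$ in $C^1$.

The germs of $\chi'''$ at finitely many points of $\R^2_*/\delta_4$ can be prescribed arbitrarily. By compactness, finitely many choices of $\chi$ thus give solutions $(w_a,\phi_a)$, $a\in\cA_1$, with $c_a>0$, such that $(c_a^\ev)_{a\in\cA_1}$ embeds $\R^2_*/\delta_2$ and $(c_a^\od)_{a\in\cA_1}$ vanishes nowhere.

It follows that $\mathcal S$ contains every smooth $f\in Y$. Indeed, $f=\sum_if_iJ_i$ with $f_i=fJ_i/|J|^2$, and
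\[
f_i=f_i^\ev+\sum_{a\in\cA_1}\frac{f_i^\od c_a^\od}{\sum_{b\in\cA_1}(c_b^\od)^2}\,(c_a-c_a^\ev).
\]
Every smooth even function of degree $0$ is a smooth function of $(c_a^\ev)_{a\in\cA_1}$, so $f$ has the required form.

\emph{Step 3 (Two futures).} Let $\cA=\cA_1\cup\{+,-\}$. Choose $0\le\sigma\in C_c^\infty(3,4)$, $\sigma\not\equiv0$, and put
\[
S_\pm=t^{-1/2}\sigma(\pm x/\sqrt t)\,1_{t>0}.
\]
By Lemma~\ref{lem:heat}, for small $\eps$ there are unique $\hat\phi_\pm,\hat w_\pm\in X_+$ with
\[
H\hat\phi_\pm=S_\pm,\qquad H\hat w_\pm=(1+\eps\hat w_\pm')\hat\phi_\pm'' .
\]
They are smooth and depend continuously on $\eps$. By uniqueness, for $t>0$ each of them is $\sqrt t$ times a profile depending on $y=x/\sqrt t$. For $\eps=0$,
\[
\hat w_+'(t,\cdot)=\int_0^t(t-s)\,G_1'''(t-s,\cdot)*S_+(s,\cdot)\,ds,\qquad G_1'''(t,x)=\frac{x(6t-x^2)}{8t^3}G_1(t,x).
\]
This is positive for $y\le-3$. By symmetry, $\hat w_-'<0$ for $y\ge3$. We fix $\eps>0$ so small that $1+\eps\hat w_\pm'>0$ and that $\hat w_\pm'\ne0$ on the support of $S_\mp$. On $\{\pm y<3\}$, the profiles of $\hat\phi_\pm$ and $\hat w_\pm$ solve linear ordinary differential equations with analytic coefficients. Hence the common zeros of $\hat w_+'$ and $\hat w_-'$ form a null set in $\{t>0\}$.

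Define the pairs $w_\pm=(x,x+\eps\hat w_\pm)$ and $\phi_\pm=(0,\eps\hat\phi_\pm)$. The functions $c_\pm$ are even, so $\mathcal S$ contains
\[
f(c_\pm-1)=(0,\eps f\hat w_\pm')
\]
for every smooth $f\in Y$. These pairs span a dense subspace of $Y_+$. Together with Step~2, this shows that $\mathcal S$ is dense in $\bY$. The choice $f=S_\mp/\hat w_\pm'$ gives $H\phi_\mp\in\mathcal S$. All other $H\phi_m$ are smooth elements of $Y$.
\end{proof}

\subsection{A closed system}

Call $(v,w)$ \emph{admissible} if $c_m>0$ for all $m$, $\ell(v_1'')\ne0$, $c^1\not\equiv c^2$, and $v'(0,\cdot)$ is nonconstant on both half-lines. This is an open condition in $\bX$, and the solution of Proposition~\ref{prop:cat} satisfies it. All perturbations below are taken small enough to preserve it.

We now generate the potentials $\phi_m$ by further diffusion equations. Given a finite set $\Theta\subset[0,\infty)^\cA$, we use the indices
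\[
s=(i,\theta)\in\{1,\dots,N\}\times\Theta,\qquad r=(a,s)\ \text{ with }a\in\cA_0,
\]
and put $\alpha_s=1+\theta\cdot\bar c$. Consider
\begin{equation}\label{eq:closed}
\left\{
\begin{aligned}
\partial_tv&=M(c)v'',\\
\partial_tz_s&=\alpha_s\psi_s'',&&\psi_s:=\Lambda(z_s-v_i)^\od+(z_s+\tau_sv_1)^\ev,\\
\partial_ty_r&=(y_r+\tau_rv_1)''+c_a\psi_s'',\\
\partial_tw_m&=w_m''+c_m\textstyle\sum_rk_{mr}y_r'',&&c_m:=w_m' .
\end{aligned}\right.
\end{equation}
The unknowns are the functions $v_i,z_s,y_r,w_m\in\bX$ and the real numbers $\tau_s,\tau_r,k_{mr}$. A solution is regular if it is a regular zero of the map, with values in a power of $\bY$, given by the difference of the two sides.

\begin{proposition}\label{prop:closed}
For suitable $\Theta$ and $\Lambda>0$, system \eqref{eq:closed} has an admissible regular solution.
\end{proposition}

\begin{proof}
Choose $\theta_0>0$ so small that the following holds for all $\theta\in[0,\theta_0]^\cA$ and all $(v,w)$ near the solution of Proposition~\ref{prop:cat}. First, $\|\theta\cdot\bar c\|_\infty\sup_\Lambda\|T_\Lambda\|\le\frac12$. Second,
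\begin{equation}\label{eq:even}
(z,\tau)\mapsto\partial_tz-(1+\theta\cdot\bar c)(z+\tau v_1^\ev)''\quad\text{is onto between the even subspaces.}
\end{equation}
This is possible because \eqref{eq:even} is an open property, which holds for $\theta=0$ as $\ell((v_1^\ev)'')=\ell(v_1'')\ne0$. We also fix a closed ball $\mathcal B\subset\R^\cA$ whose interior contains the range of $\bar c$, and require $|\theta\cdot\xi|\le\frac12$ for $\xi\in\mathcal B$.

\emph{Step 1 (Local feedback).} Supplement \eqref{eq:open} with the equations
\[
H\phi_m=S[\Phi_m],
\]
where the entries of the parameters $\Phi_m$ lie in $C^3(\mathcal B)$. Proposition~\ref{prop:cat} provides a solution. In the order $(v,\phi,w)$, the linearization is, up to compact operators, triangular with Fredholm diagonal. Hence it is Fredholm.

The full derivative has dense range. Variations of $\Phi$ affect only the equations for $\phi$, where they give a dense subspace. Variations of $\phi$ then give a dense subspace in the equations for $w$, by Lemma~\ref{lem:dense}(i). Finally, variations of $w$ do so in the equation for $v$, by Lemma~\ref{lem:dense}(i) and \eqref{eq:onto}.

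The functions $\xi\mapsto(1+\theta\cdot\xi)^{-1}$, $\theta\in[0,\theta_0]^\cA$, span a dense subspace of $C^3(\mathcal B)$, since their derivatives in $\theta$ at $0$ give all monomials. By Lemma~\ref{lem:ift}(ii), there is a finite set $\Theta\subset[0,\theta_0]^\cA$ such that \eqref{eq:open}, together with
\begin{equation}\label{eq:feed}
H\phi_m=\sum_{r=(a,s)}k_{mr}\,c_a\,g_s,\qquad g_s=J_i/\alpha_s,
\end{equation}
has an admissible regular solution $Z_\infty=(v,\phi,w,k)$. Let $\cF_\infty$ be the corresponding map.

\emph{Step 2 (Division by fast diffusion).} Let $\cF_\Lambda$ be obtained from $\cF_\infty$ by replacing $g_s$ with
\[
g_s^\Lambda=-\big(I-T_\Lambda(\alpha_s-1)\big)^{-1}T_\Lambda J_i .
\]
Here $\alpha_s-1$ acts by multiplication, which preserves odd functions, and the inverse is a Neumann series. By Lemma~\ref{lem:heat}(ii), the maps $\cF_\Lambda$ are uniformly bounded in $C^2$ near $Z_\infty$, and the inverse converges strongly to multiplication by $1/\alpha_s$. Thus $\cF_\Lambda(Z_\infty)\to0$. Denoting variations by dots, we also have
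\[
\dot g_s^\Lambda=\big(I-T_\Lambda(\alpha_s-1)\big)^{-1}T_\Lambda(\dot\alpha_sg_s^\Lambda-\dot J_i)\longrightarrow\dot g_s .
\]
At $Z_\infty$ we can therefore write $D\cF_\Lambda=D\cF_\infty+\iota E_\Lambda$. Here $\iota$ is the inclusion of the components \eqref{eq:feed}. The operators $E_\Lambda$ act only on $(\dot v,\dot c,\dot k)$. With $\dot c$ measured in $C^0$, they are uniformly bounded and tend to zero strongly.

Let $R$ be a bounded right inverse of the surjective Fredholm operator $D\cF_\infty$. The $(\dot v,\dot c,\dot k)$-component of $R\iota$ is compact. This is clear for $\dot c$ and $\dot k$. For $\dot v$ it follows from the equation $\partial_t\dot v-M(c)\dot v''=M(\dot c)v''$ and Lemma~\ref{lem:fred}. Hence $\|E_\Lambda R\iota\|\to0$. For large $\Lambda$, the operator $D\cF_\Lambda R=I+\iota E_\Lambda R$ thus has the uniformly bounded inverse
\[
I-\iota(I+E_\Lambda R\iota)^{-1}E_\Lambda R .
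\]
By Lemma~\ref{lem:ift}(i), we can fix $\Lambda$ such that $\cF_\Lambda$ has an admissible regular zero $(v,\phi,w,k)$.

\emph{Step 3 (Passage to \eqref{eq:closed}).} The odd part of the second equation in \eqref{eq:closed} is
\[
H_\Lambda\psi_s^\od=\Lambda\big((\alpha_s-1)(\psi_s^\od)''-J_i\big).
\]
It determines $\psi_s^\od$, hence $z_s^\od$, and gives $(\psi_s^\od)''=g_s^\Lambda$. The even part is solved by $z_s^\ev=0$, $\tau_s=0$. Since $\ell(v_1'')\ne0$, the third equation has a solution $(y_r,\tau_r)$. Then
\[
H\Big(\sum_rk_{mr}y_r-\phi_m\Big)=\Big(\sum_rk_{mr}\tau_r\Big)v_1'' .
\]
Applying $\ell$ shows that $\sum_rk_{mr}\tau_r=0$. Hence $\sum_rk_{mr}y_r''=\phi_m''$, and we have a solution of \eqref{eq:closed}.

The same procedure solves the linearized system with an arbitrary right-hand side. The even part of its second equation involves only $(\dot z_s^\ev,\dot\tau_s)$ and is solvable by \eqref{eq:even}. Whatever $\dot v$ and $\dot w$ are, the odd part then gives $\dot\psi_s''=\dot g_s^\Lambda+f_s$, where $f_s$ depends only on the right-hand side. Let $f_r$ be the right-hand side of the third equation. By surjectivity of $D\cF_\Lambda$, choose $(\dot v,\dot\phi,\dot w,\dot k)$ with the prescribed right-hand sides in the equations for $v$ and $w$, and with the right-hand side $\sum_rk_{mr}(c_af_s+f_r)$ in the equation for $\phi_m$. Finally, solve the third equation for $(\dot y_r,\dot\tau_r)$. The difference between $\dot\phi_m$ and the variation of $\sum_rk_{mr}y_r$ is mapped by $H$ to a multiple of $v_1''$. As before, it is a multiple of $x$, so the fourth linearized equation holds.
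\end{proof}

\subsection{Proof of Theorem~\ref{thm:ss}}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
We show that \eqref{eq:closed} is a regular limit of systems of the form \eqref{eq:sys}. To remove the nonlocal operation $\sharp$, we give each unknown function a twin, marked with $\sharp$, and read even and odd parts as half-sums and half-differences of twins. The systems below are invariant under exchanging all twins. We look for solutions in which each twin is the image of its partner under $\sharp$. The equations of the twins then follow from those of their partners, so the unknowns and the spaces remain those of \eqref{eq:closed}.

\emph{Step 1 (A symmetric network).} Let $\mathcal N$ consist of the indices $i\in\{1,\dots,N\}$, $s$, $r$ and their twins. We call the elements of $\mathcal N\cup\{0\}$ \emph{nodes}, and the indices $m$ and their twins \emph{catalysts}. For $\eta>0$, define $F\in\R^{\mathcal N}$ by $F_i=v_i$, $F_s=\eta z_s$, $F_r=\eta^4y_r$, and likewise for twins. With $\chi_r=\psi_s+\eta(y_r+\tau_rv_1)$, define a symmetric matrix $Q$ by
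\[
F\cdot QF=\sum_i\big(v_i^2+(v_i^\sharp)^2\big)+2\eta\sum_s\Big(\Lambda\big((z_s-v_i)^\od\big)^2+\big((z_s+\tau_sv_1)^\ev\big)^2\Big)+\eta^3\sum_r\big(\chi_r^2+(\chi_r^\sharp)^2\big).
\]
It is positive definite, and $\Pi=QF$ satisfies
\[
\Pi_i=v_i+O(\eta),\qquad\Pi_s=\psi_s+O(\eta^2),\qquad\Pi_r=\chi_r .
\]
Put $\Pi_0=0$. Define symmetric conductances between nodes by
\[
\kappa_{ij}=c_{ij}\ \ ((i,j)\in\cE),\qquad\kappa_{s0}=\eta\alpha_s,\qquad\kappa_{rs}=\eta^3,\quad\kappa_{r0}=\eta^4c_a\ \ (r=(a,s)),
\]
and likewise for twins; all others are zero. Define $\xi_m\in\R^{\mathcal N}$ by $\xi_m\cdot F=\sum_rk_{mr}y_r$, and consider
\begin{equation}\label{eq:net}
\partial_tF_\nu=\sum_\mu\kappa_{\nu\mu}(\Pi_\nu-\Pi_\mu)''\quad(\nu\in\mathcal N),\qquad\partial_tw_m=w_m''+c_m\,\xi_m\cdot F'' .
\end{equation}
Divide the equations for $F_s$ and $F_r$ by $\eta$ and $\eta^4$. Since $(\Pi_r-\Pi_s)/\eta=y_r+\tau_rv_1+O(\eta)$, the result is polynomial in $\eta$ and reduces to \eqref{eq:closed} at $\eta=0$. By Lemma~\ref{lem:ift}(i), we can fix $\eta>0$ such that \eqref{eq:net} has an admissible regular solution. The numbers $\tau,k$, on which $Q$ and $\xi_m$ depend, remain among the unknowns.

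Assign to each catalyst a node $\pi(m)$, compatibly with twins: $\pi((i,j))=i$, and $\pi(a)=0$ for $a\in\cA$. The node $0$ is its own twin. A catalyst enters only conductances incident to its node. Thus
\begin{equation}\label{eq:kappa}
\kappa_{\nu\mu}=b_{\nu\mu}+\sum_{\pi(m)=\nu}b_{m\mu}c_m+\sum_{\pi(m)=\mu}b_{m\nu}c_m
\end{equation}
with constants $b_{\nu\mu}=b_{\mu\nu}\ge0$ and $b_{m\mu}\ge0$.

\emph{Step 2 (Choice of $K$ and $B$).} Take one species for each node and one for each catalyst. The \emph{group} of a node $\nu$ consists of $\nu$ and the catalysts with $\pi(m)=\nu$. Let $\rho=1/(|\mathcal N|+1)$. For $\eps>0$, introduce the linear forms in $u$
\[
c_m=\frac{u_m}{\eps\rho},\qquad f_\nu=\frac1{\eps^2\rho}\Big(u_\nu+\sum_{\pi(m)=\nu}u_m-\rho\sum_ju_j\Big)\quad(\nu\in\mathcal N),
\]
where the last sum runs over all species. They are coordinates on $\{\sum_ju_j=1\}$. In these coordinates, $u_\nu=\rho+O(\eps)$ for every node. Define $B$ by
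\[
u\cdot Bu=\rho\,\tilde f\cdot Q\tilde f,\qquad\tilde f=f+\eps Q^{-1}\sum_mc_m\xi_m .
\]
This matrix is positive semidefinite. With $(Q\tilde f)_0=0$, differentiation gives
\[
(Bu)_\nu-(Bu)_0=\eps^{-2}(Q\tilde f)_\nu,\qquad(Bu)_m-(Bu)_{\pi(m)}=\xi_m\cdot\tilde f .
\]
Within a group, let all exchange rates equal $1/\rho$. For nodes $\nu,\mu$ and catalysts $m,l$ in different groups, let
\[
\rho K_{\nu\mu}=\eps^4(b_{\nu\mu}+\eps),\qquad\rho K_{m\mu}=\eps^3(b_{m\mu}+\eps),\qquad\rho K_{ml}=\eps^3 .
\]
Then Assumption~\ref{ass} holds. Let $\mathcal J_{ij}=-\mathcal J_{ji}$ be the summand in the bracket of \eqref{eq:sys}, including the factor $K_{ij}$. Substitution gives
\begin{align*}
\mathcal J_{\nu\mu}&=\rho\eps^2b_{\nu\mu}\big((Qf)_\nu-(Qf)_\mu\big)'+O(\eps^3),\\
\mathcal J_{m\mu}&=\rho\eps^2b_{m\mu}c_m\big((Qf)_{\pi(m)}-(Qf)_\mu\big)'+O(\eps^3)\qquad(\mu\ne\pi(m)),\\
\mathcal J_{m\pi(m)}&=\rho\eps\,(c_m'+c_m\,\xi_m\cdot f')+O(\eps^2).
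\end{align*}
Moreover, $\mathcal J_{ml}$ is $O(\eps^2)$ within a group and $O(\eps^3)$ between groups. All remainders are linear in $(f',c')$, with coefficients that are polynomial in $(\eps,f,c)$ and smooth in $(\tau,k)$.

Put $f=F'$ and $c=w'$. Then \eqref{eq:sys} is the $x$-derivative of
\begin{equation}\label{eq:last}
\partial_tF_\nu=\frac1{\rho\eps^2}\sum_{i\text{ in the group of }\nu}\ \sum_{j\text{ outside it}}\mathcal J_{ij},\qquad\partial_tw_m=\frac1{\rho\eps}\sum_{j\ne m}\mathcal J_{mj}.
\end{equation}
This system is polynomial in $\eps$, and by \eqref{eq:kappa} it reduces to \eqref{eq:net} at $\eps=0$. Lemma~\ref{lem:ift}(i) gives an admissible solution of \eqref{eq:last} for small $\eps>0$. Its parameters $\tau,k$ fix $B$.

For small $\eps$, the corresponding pair $(u^1,u^2)$ takes values in $\cP$. Each $u_j$ is the derivative of a linear combination of $x$, $F$ and $w$, and the time derivative of this combination is $\sum_i\mathcal J_{ji}$. This gives (i). Smoothness on $\R^2_*$ follows from Schauder theory, and (ii) and (iii) follow from admissibility.
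\end{proof}

\section{Blow-up and non-uniqueness on an interval}\label{sec:int}

We correct the self-similar solutions by a term which vanishes at the singular point and restores the boundary condition. The argument uses weighted spaces in the manner of Kondrat'ev \cite{K}.

\begin{proposition}\label{prop:loc}
Let $A$ be a smooth matrix field on $\cD$ such that $D^2h\,A$ is symmetric and positive definite. Let $v_*\in\bX^n$ be a smooth solution of
\begin{equation}\label{eq:v}
\partial_tv=A(v')v''
\end{equation}
with $v_*'$ taking values in $\cD$. For small $t_0>0$ there is a pair $v$ of solutions of \eqref{eq:v} in $W^{1,2}_2((-t_0,t_0)\times(-1,1))$ which agree for $t<0$, are smooth up to $x=\pm1$ away from the origin, and satisfy $\partial_tv(t,\pm1)=0$. Moreover, $v'$ takes values in a compact subset of $\cD$, and $v'-v_*'\to0$ at the origin.
\end{proposition}

\begin{proof}
Let $L=\partial_t-A(v_*')\partial_x^2-A_1\partial_x$ be the linearization of \eqref{eq:v} at $v_*$. The coefficient $A_1$ is smooth of degree $-1$.

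\emph{Step 1 (Choice of a weight).} For $\zeta\in\mathbb C$ let $L_\zeta=\varrho^{-\zeta}L\varrho^\zeta$. On the complexifications of $\bX^n$, $X_-^n$ and $X_+^n$, this is a holomorphic family of compact perturbations of $L$. By Lemma~\ref{lem:fred} it is Fredholm, with index zero on $\bX^n$.

Let $\zeta$ be real, $Lz=0$, and $\varrho^{-\zeta}z\in X_-^n$ or $X_+^n$. By Schauder estimates, $z$ is smooth away from the origin, up to $t=0$. Put
\[
E(t)=\int_\R\bar z'\cdot D^2h(v_*')z'\,dx .
\]
In the first case, $z'$ and its derivatives are square integrable in $x$ if $\zeta<-1$. In the second case they decay rapidly in $x$, by scaling, because $z$ vanishes to infinite order on $\{t=0,\ x\ne0\}$. We have $\partial_tz'=(A(v_*')z''+A_1z')'$ and $|A_1|^2+|v_*''|^2+|\partial_tv_*'|\le C/|t|$. The energy estimate therefore gives $dE/dt\le CE/|t|$, with $C$ independent of $\zeta$. On the other hand, $E(16t)=4^{2\zeta+1}E(t)$. It follows that $L_\zeta$ is injective on $X_-^n$ for $\zeta\ll0$, and on $X_+^n$ for $\zeta\gg0$.

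A holomorphic Fredholm family on $\mathbb C$ which is injective at one point is injective outside a discrete set \cite[Section~XI.8]{GGK}. Hence $L_\zeta$ is injective, and thus invertible, on $\bX^n$ outside a closed discrete set. This set is periodic with period $2\pi i/\log4$. We can therefore fix $\gamma,\beta>0$ such that $L_\zeta$ is invertible for $|\operatorname{Re}\zeta-\gamma|\le\beta$.

\emph{Step 2 (A right inverse on the plane).} For $r\in4^{\mathbb Z}$ and pairs $z,f$ which agree for $t<0$, write
\[
[z]_r=\|r^{-1}z\circ\delta_r\|_{W^{1,2}_4(\cR_1)},\qquad\langle f\rangle_r=\|r\,f\circ\delta_r\|_{L^4(\cR_1)} .
\]
Let $f$ be real and supported in $\cR_1$. For $\lambda=4^\zeta$ with $\zeta$ in the strip, extend $f$ to $f_\lambda$ by $f_\lambda\circ\delta_4=\frac\lambda4f_\lambda$. By Step~1 there is a unique $z_\lambda$ with $Lz_\lambda=f_\lambda$ and $z_\lambda\circ\delta_4=4\lambda z_\lambda$, and it is holomorphic in $\lambda$. Put
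\[
\mathcal Gf=\operatorname{Re}\frac1{2\pi i}\oint_{|\lambda|=4^\gamma}z_\lambda\,\frac{d\lambda}\lambda .
\]
Then $L\mathcal Gf=f$. Moving the contour to $|\lambda|=4^{\gamma\pm\beta}$ gives $[\mathcal Gf]_r\le Cr^\gamma\min(r,1/r)^\beta\langle f\rangle_1$. By rescaling and summing over annuli, $\mathcal G$ extends to a right inverse of $L$ with
\[
\sum_rr^{-\gamma}[\mathcal Gf]_r\le C\sum_rr^{-\gamma}\langle f\rangle_r .
\]

\emph{Step 3 (The boundary).} On $\mathcal Q=(-1,1)^2$, let $\mathcal X$ and $\mathcal Y$ be the spaces of pairs which agree for $t<0$ and have finite norms
\[
\|z\|_{W^{1,2}_4(\mathcal Q\cap\{\varrho>1/16\})}+\sum_{r\le1/16}r^{-\gamma}[z]_r,\qquad\sum_rr^{-\gamma}\langle f1_{\mathcal Q}\rangle_r ,
\]
respectively. Elements of $\mathcal X$ are required to be locally $W^{1,2}_4$ away from the origin and to vanish at $x=\pm1$. No initial condition is imposed. We have $|z'|\le C\varrho^\gamma\|z\|_{\mathcal X}$.

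Let $\mathcal G_b$ solve the Cauchy--Dirichlet problem for $L$, with zero data, on $\mathcal Q\cap\{|x|>\frac14\}$. By causality it preserves pairs. Choose smooth cutoffs $\chi_1(x)$ and $\chi_2(x)$, equal to one for $|x|\le\frac12$ and $|x|\ge\frac12$, and supported in $|x|<1$ and $|x|>\frac14$, respectively. Then
\[
\mathcal G_0f=\chi_1\mathcal G(f1_{|x|<1/2})+\chi_2\mathcal G_b(f1_{|x|\ge1/2})
\]
defines a bounded operator from $\mathcal Y$ to $\mathcal X$. The commutators $[L,\chi_j]$ are of first order and supported away from the origin, so $L\mathcal G_0-I$ is compact. Thus $L\mathcal X$ is closed and of finite codimension in $\mathcal Y$. Functions vanishing near $\{t=0\}$ are dense in $\mathcal Y$. Hence there are $t_1>0$ and a finite-dimensional space $\mathcal Y_0$ of functions vanishing for $|t|<t_1$ such that $L\mathcal X+\mathcal Y_0=\mathcal Y$.

\emph{Step 4 (The nonlinear problem).} Let $\varphi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. Let $\chi_\pm(x)$ be smooth, equal to one near $\pm1$ and zero for $\pm x<\frac12$. Put
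\[
z_{t_0}(t,x)=\varphi(t/t_0)\sum_\pm\chi_\pm(x)\big(v_*(0,\pm1)-v_*(t,\pm1)\big).
\]
Then $\|z_{t_0}\|_{W^{1,2}_4}\le Ct_0^{1/4}$. Near zero, consider the maps
\[
\mathcal X\times\mathcal Y_0\ni(z,f)\longmapsto\partial_tv-A(v')v''+f\in\mathcal Y,\qquad v=v_*+z_{t_0}+z .
\]
They are uniformly $C^2$, because $|v_*''|\le C/\varrho$ and $\sup_{\cR_r}|z'|\le C([z]_{r/4}+[z]_r+[z]_{4r})$ for $r\le1/16$. As $t_0\to0$, their values at zero tend to zero, and their derivatives there tend to the surjective operator $(z,f)\mapsto Lz+f$. Lemma~\ref{lem:ift}(i) provides zeros which tend to $0$.

For small $t_0<t_1$, the resulting $v$ solves \eqref{eq:v} for $|t|<t_0$, with $v(t,\pm1)=v_*(0,\pm1)$. The difference $v'-v_*'$ is uniformly small, and it is $O(\varrho^\gamma)$ at the origin. Schauder theory gives smoothness away from the origin. Finally, $v''$ and $\partial_tv$ have norm $O(r^{1/2})$ in $L^2(\cR_r)$, so $v\in W^{1,2}_2$.
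\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Apply Proposition~\ref{prop:loc} to the pair $v_*=(v^1,v^2)$ of Theorem~\ref{thm:ss}, and restrict to $|t|\le t_0/2$. The two components of $U=v'$ are weak solutions of \eqref{eq:red}, and their flux $A(U)U'=\partial_tv$ vanishes at $x=\pm1$. We shift time so that $T_*=t_0/2$ and $T=t_0$. Item (i) is contained in the proposition. Items (ii) and (iii) follow from Theorem~\ref{thm:ss}, since $v_*'$ is invariant under $\delta_4$ and $v'-v_*'\to0$ at the singular point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A strong solution $\hat U$ belongs to $C([0,T_*];H^1)$, so it is continuous on $[0,T_*]\times\overline\Omega$. Suppose that it agrees with the solution $U$ of Theorem~\ref{thm:int} up to a time $t_1<T_*$. Shortly after $t_1$, the difference $W=\hat U-U$ is uniformly small, so $D^2h(U)A(\hat U)$ is coercive. Since $U$ is smooth there, testing with $D^2h(U)W$ gives
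\[
\frac d{dt}\int_\Omega W\cdot D^2h(U)W\le C\int_\Omega|W|^2 .
\]
By Gronwall's lemma and continuation, $\hat U=U$ for all $t<T_*$. This contradicts Theorem~\ref{thm:int}(ii).
\end{proof}

\begin{remark}\label{rem:B0}
Blow-up in dimension one also occurs for $B=0$ if the rates are smooth positive functions $K_{ij}(u)=K_{ji}(u)$. In the proof of Proposition~\ref{prop:lin}, append further small components to $V$, so that $V'$, and hence $v'$, embeds $\R^2_*/\delta_4$. Put $u_i=(1+\eps v_i')/(N+1)$ for $0\le i\le N$, with $v_0=0$. As $\sum_iv_i=0$, system \eqref{eq:sys} with $B=0$ follows from
\[
(N+1)\,\partial_tv_i=\sum_{j\ne i}K_{ij}\big((v_i-v_j)''+\eps(v_j'v_i''-v_i'v_j'')\big),\qquad1\le i\le N .
\]
By \eqref{eq:onto}, for small $\eps$ these equations have a smooth solution $K_{ij}$ of degree $0$ close to $(N+1)c_{ij}$. Since $u$ is an embedding of the torus, $K_{ij}$ extends to a smooth positive function of $u\in\overline\cP$. Proposition~\ref{prop:loc} then applies.
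\end{remark}

\section*{Appendix: Microscopic interpretation}

This paragraph is formal and is not used in the proofs. Consider a lattice of mesh size $\delta$ in which each site holds one particle, and let a particle of species $i$ feel the mean-field potential $(Bu)_i$. Suppose that neighbouring particles of species $i$ and $j$ are exchanged at rate $\delta^{-2}K_{ij}e^{-\Delta E/2}$, where $\Delta E$ is the resulting change of potential energy. If correlations are neglected, the net flow of species $i$ from $x+\delta$ to $x$ due to such exchanges is
\[
\delta^{-2}K_{ij}\big(u_i(x+\delta)u_j(x)e^{\delta P'/2}-u_i(x)u_j(x+\delta)e^{-\delta P'/2}\big),\qquad P=(Bu)_i-(Bu)_j,
\]
to leading order. Expanding in $\delta$ yields \eqref{eq:sys}. In our example the groups of species exchange slowly with one another, and a dilute member of a group speeds up this exchange where it is present. The interaction $B$ steers these catalysts, and they in turn make the mixture reproduce its own pattern at a four times smaller scale, in a sixteen times shorter time.

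\end{document}
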